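\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Sc}{\mathfrak S}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{remark}[thm]{Remark}

\title{Sharp orthonormal Strichartz estimates for Schr\"odinger operators with slowly decaying potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a perturbation theorem for orthonormal Strichartz estimates in which the potential need not be Kato-smooth with respect to the Laplacian. It gives all the estimates of the free equation, globally in time and with both endpoints, for potentials of order $|x|^{-\mu}$, $0<\mu<2$, that are repulsive at infinity or have an attractive tail $-Z|x|^{-\mu}$. No spectral condition is imposed at zero energy. In particular the estimates hold on the continuous subspace of the hydrogen atom, and of every Coulomb potential with finitely many centres and nonzero total charge.
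\end{abstract}

\section{Introduction}

Let $H=-\Delta+V$ on $L^2(\R^d)$, $d\ge2$. We study the orthonormal Strichartz estimates
\begin{equation}\label{intro}
\Big\|\sum_n\nu_n|e^{-itH}P_{\ac}(H)f_n|^2\Big\|_{L^p_tL^q_x}\ls\|\nu\|_{\ell^\alpha},\qquad \frac2p+\frac dq=d,
\end{equation}
where $\{f_n\}$ is an orthonormal system. For $\alpha=1$ they are equivalent to the usual Strichartz estimates. Larger values of $\alpha$ are needed to treat infinitely many fermions.

Our aim is to prove \eqref{intro} for potentials that decay more slowly than $|x|^{-2}$. Hoshiya \cite{H1} showed that \eqref{intro} with $\alpha>1$ passes from $H_0$ to $H=H_0+Y^*Z$ if $Y$ is $H_0$-smooth and $ZP_{\ac}(H)$ is $H$-smooth. This covers very short range and inverse square potentials. For $V$ of size $|x|^{-\mu}$ with $\mu<2$, scaling shows that $|V|^{1/2}$ is not $(-\Delta)$-smooth, and this case is left open in \cite{H1}. For the Coulomb potential no other factorization can help, since the unmodified wave operators do not exist. We dispense with smoothness relative to $-\Delta$, asking instead for regularity of the long range part of $V$ and a smoothing estimate for $H$ alone.

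The free case is now understood. It was initiated by Frank--Lewin--Lieb--Seiringer \cite{FLLS} and developed in \cite{FS1,FS2,BHLNS}. Hadama--Toyoshima \cite{HT} proved the conjectured endpoint estimate at $q=\frac{d+1}{d-1}$, and the critical case $\alpha=p$ for $d\ge3$, for every family satisfying the hypotheses of Keel--Tao \cite{KT}. Gong--Hadama--Toyoshima \cite{GHT} settled the remaining cases. Other results with potentials, based on Kato smoothness or on a dispersive estimate, are in \cite{H2,H3}.

For positive, repulsive, slowly decaying potentials, the usual Strichartz estimates are due to Mizutani \cite{M}; see also Taira \cite{Ta}. For negative Coulomb-like potentials in one dimension, Hoshiya--Taira \cite{HoT} proved dispersive and orthonormal estimates. For the three-dimensional hydrogen atom the spectral density does not vanish at zero energy, so the decay is no better than $|t|^{-1}$; see \cite{FoS}, and Gao--Jia--Zhang \cite{GJZ} for the sharp dispersive estimate. Thus \cite{KT,HT} cannot be applied to its propagator with the free decay rate. We know of no earlier proof of the full range in \eqref{intro} for this operator, even with $\alpha=1$.

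One difficulty is that frequency-localized estimates with $\alpha>1$ cannot simply be summed. We instead factor the part of the propagator where the kinetic energy dominates, at all energies at once, through one Keel--Tao family. Here we use the modifiers of Isozaki--Kitada \cite{IK}, which were applied to Strichartz estimates in \cite{BT,M}. We also use the directional smoothing effect of \cite{KPV} and, in the spirit of \cite{IKe}, replace ordering in time by ordering in space. On the remaining region we combine smoothing with a short time parametrix, as in \cite{ST}. For attractive potentials this last step is not summable over dyadic annuli. We recover summability from a Schatten estimate between different annuli, using low energy WKB solutions (compare \cite{DS,HoT}).

Section 2 states the results, Section 3 collects the tools, and Section 4 contains the proofs.

\section{Main Results}

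\subsubsection*{Notations}
\begin{itemize}
\item $D=-i\nabla$. The $L^2$ norm in all variables present is $\|\cdot\|$, and $\|u\|_\Omega$ is the norm of $L^2(\R\times\Omega)$.
\item We put $\hat u(E,x)=(2\pi)^{-1/2}\int e^{itE}u(t,x)\,dt$, and say that $u$ has \emph{energies in $I$} if $\hat u$ is supported in $E\in I$.
\item $(p,q)$ is \emph{admissible} if $2/p+d/q=d$, $p\ge1$ and $1\le q<\infty$. We put $q_*=\frac{d+1}{d-1}$ and $\alpha=\min\{\frac{2q}{q+1},p\}$. Thus $\alpha=p$ exactly when $q\ge q_*$.
\item A family of operators $S(t):\mathcal H\to L^2(\R^d)$ satisfies the \emph{sharp estimates} if, for all admissible $(p,q)$ and all orthonormal systems $\{f_n\}$ in $\mathcal H$,
\begin{equation}\label{ons}
\Big\|\sum_n\nu_n|S(t)f_n|^2\Big\|_{L^p_tL^q_x}\ls
\begin{cases}\|\nu\|_{\ell^\alpha},&q\ne q_*,\\ \|\nu\|_{\ell^{\alpha,1}},&q=q_*.\end{cases}
\end{equation}
\end{itemize}

\begin{assump}\label{A}
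$d\ge2$, $0<\mu<2$, $0<\delta\le\min\{\mu,1-\mu/2\}$, and $V=V_1+V_2$ is real with
\[
|\partial^\gamma V_1(x)|\le C_\gamma\jb x^{-\mu-|\gamma|}\ \text{ for all }\gamma,\qquad
|V_2(x)|\ls\jb x^{-\mu/2-\delta}\sum_n|x-x_n|^{-1}
\]
for finitely many points $x_n$. If $d=2$, $V_2$ is also bounded.
\end{assump}

\subsubsection*{Kato's smooth perturbation theory}
Let $A$ be bounded, and suppose that $\|A(H-E-i\epsilon)^{-1}A^*\|\le C_0$ for $E\in I$ and small $\epsilon>0$. Kato's theorem gives $\|Ae^{-itH}1_I(H)f\|^2\ls C_0\|f\|^2$; see \cite[Section XIII.7]{RS}. Under Assumption \ref{A}, $D(H)=H^2(\R^d)$ and $H$ has no positive eigenvalues. The limiting absorption principle gives the above bound for $A=\jb x^{-s}$, $s>1/2$, and compact $I\subset(0,\infty)$; see \cite[Section XIII.13]{RS} and \cite[Section 30.2]{Ho}. In particular $P_{\ac}(H)=1_{(0,\infty)}(H)$.

Our perturbation theorem assumes a smoothing estimate that is uniform in the energy:
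\begin{equation}\label{K}
\|e^{-itH}1_{[\lambda^2,4\lambda^2]}(H)Pf\|^2_{\{|x|\le R\}}\ls\frac R\lambda\min\{1,\lambda R^{\mu/2}\}^\beta\|f\|^2
\qquad(\lambda>0,\ R\ge1).\tag{K$_\beta$}
\end{equation}

\begin{thm}\label{T1}
Let $V$ satisfy Assumption \ref{A}, and let $P=1_I(H)$ for a Borel set $I\subset(0,\infty)$.
\begin{enumerate}
\item[(1)] If \eqref{K} holds for some $\beta>1$, then $e^{-itH}P$ satisfies the sharp estimates.
\item[(2)] If $V_1=-Z|x|^{-\mu}$ for large $|x|$, with $Z>0$, then $\beta=1$ suffices.
\end{enumerate}
\end{thm}

The hypothesis can be verified for both signs of the potential.

\begin{thm}[Slowly decaying potentials]\label{T2}
Let $V$ satisfy Assumption \ref{A}. Then $e^{-itH}1_{[E_0,\infty)}(H)$ satisfies the sharp estimates for every $E_0>0$. So does $e^{-itH}P_{\ac}(H)$ if one of the following holds for large $|x|$:
\begin{enumerate}
\item[(R)] $-x\cdot\nabla V_1(x)\ge c|x|^{-\mu}$ with $c>0$;
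\item[(A)] $V_1(x)=-Z|x|^{-\mu}$ with $Z>0$.
\end{enumerate}
\end{thm}

Taking $\mu=1$ and $\delta=1/2$ gives the following.

\begin{corollary}[Coulomb potentials]
Let $d\ge3$ and $V(x)=\sum_{n=1}^MZ_n|x-x_n|^{-1}$, where $Z_n\in\R$ and $\sum_nZ_n\neq0$. Then $e^{-itH}P_{\ac}(H)$ satisfies the sharp estimates, including the Keel--Tao endpoint.
\end{corollary}

\begin{remark}[Optimality]
As $|y|\to\infty$, $H_y=-\Delta+V(\cdot+y)$ tends to $-\Delta$ in the strong resolvent sense. Hence $e^{-itH_y}1_{(0,\infty)}(H_y)\to e^{it\Delta}$ strongly. By Fatou's lemma, every estimate \eqref{intro} for $H$ implies the same estimate for $-\Delta$. By \cite{FLLS,FS2}, $\alpha$ therefore cannot be increased, and $\ell^{\alpha,1}$ cannot be replaced by $\ell^\alpha$ at $q_*$.
\end{remark}

\begin{remark}
Case (R) contains the smooth potentials of \cite{M}, without the requirement that $V$ be positive everywhere; zero may even be an eigenvalue. Some condition at low energy is necessary, by the counterexamples of \cite{GVV}. We do not treat attractive potentials whose leading term is not a radial power, nor local singularities stronger than Coulomb.
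\end{remark}

\section{Preliminaries}

\subsubsection*{Schatten spaces}
Fix an admissible pair, so that $\alpha'=\max\{p',2q'\}$. Let $\Sc^\infty$ denote the bounded operators, and put
\[
N(S)=\sup\{\|WS\|_{\Sc^{2\alpha'}(\mathcal H\to L^2_{t,x})}:\ W\ge0,\ \|W\|_{L^{2p'}_tL^{2q'}_x}\le1\}.
\]
For $q=q_*$ we use the weak Schatten class, which is normable. By the duality principle \cite{FS1,BHLNS}, \eqref{ons} is equivalent to $N(S)<\infty$. We shall use three elementary facts.
\begin{itemize}
\item $N$ is a norm invariant under parabolic scaling, and $N(mSB)\le\|m\|_\infty N(S)\|B\|$ for functions $m(t,x)$ and operators $B$.
\item Let $\omega\ge0$ and $\int\omega\ls1$. We call $Sg=\int\omega(s)^{1/2}S_sg(s)\,ds$, $g\in L^2(\R;\mathcal H)$, an \emph{average} of the $S_s$. Since $SS^*=\int\omega(s)S_sS_s^*\,ds$, we have $N(S)\ls\sup_sN(S_s)$.
\item If the operators $A_k$ have orthogonal ranges, and so do the $A_k^*$, the singular values of $\sum A_k$ are those of all the $A_k$. Hence
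\begin{equation}\label{block}
\Big\|\sum_kA_k\Big\|_{\Sc^{\alpha'}}\ls\big\|(\|A_k\|_{\Sc^{\alpha'}})_k\big\|_{\ell^{\alpha'}},
\end{equation}
and the same holds with the weak class in place of $\Sc^{\alpha'}$ on both sides.
\end{itemize}

\subsubsection*{Orthonormal Strichartz estimates for dispersive families}
A strongly continuous family $U(t):\mathcal H\to L^2(\R^d)$, with $\mathcal H$ separable, is \emph{dispersive} if
\[
\|U(t)\|\le C,\qquad\|U(t)U(s)^*\|_{L^1\to L^\infty}\le C|t-s|^{-d/2}.
\]

\begin{thm}[\cite{HT}]\label{HT}
A dispersive family satisfies $N(U)\le C'$, where $C'$ depends only on $C,d,q$.
\end{thm}

\begin{proof}
This is \cite[Theorem 1.4, Corollary 1.6]{HT}, except when $d=2$ and $q>3$. That case is proved for $e^{it\Delta}$ in \cite{GHT}. For general $U$ we add \eqref{block} to the argument of \cite{KT}.

Here $q'=p$ and $\alpha'=p'>3$. Let $T_j$ be the part of $UU^*$ where $2^j\le|t-s|<2^{j+1}$, and consider
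\[
\|W_1T_jW_2\|_{\Sc^n}\ls2^{j(1-1/n-1/a-1/b)}\|W_1\|_{L^{2n}_tL^a_x}\|W_2\|_{L^{2n}_tL^b_x}.
\]
For $n=a=b=2$, and for $n=\infty$, $a=b=2$, this follows from the kernel bound. For $n=b=\infty$, $a>2$, and symmetrically, it follows from the non-endpoint Strichartz estimates on intervals of length $2^j$, as in \cite[Lemma 4.1]{KT}. By interpolation it holds for $n=p'$ and $1/a,1/b\in(1/p',1/2)$. This interval contains $1/(2p)$.

By \cite[Lemma 5.1]{KT}, write $W=\sum_kW_k$ with disjoint supports, where $W_k(t)$ is supported on a set of measure $\ls2^k$ and
\[
|W_k(t)|\le c_k(t)2^{-k/(2p)},\qquad\|c(t)\|_{\ell^{2p}}\ls\|W(t)\|_{L^{2p}}.
\]
Choosing $a,b$ on suitable sides of $2p$, we get for some $\epsilon>0$
\[
\|W_kT_jW_l\|_{\Sc^{p'}}\ls2^{-\epsilon|k-j|-\epsilon|l-j|}\|c_k\|_{L^{2p'}}\|c_l\|_{L^{2p'}}.
\]
Sum over $j$ by \eqref{block}, with $k-j$ and $l-j$ fixed, and use $\ell^{2p}\subset\ell^{2p'}$. Then sum over the two differences.
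\end{proof}

\subsubsection*{Dyadic annuli}
By scaling we assume $|x_n|\le1/2$. Let $\Omega_0=\{|x|\le2\}$ and $\Omega_k=\{2^{k-1}\le|x|\le2^{k+1}\}$ for $k\geq1$. Let $\Omega_k^*$ be the union of $\Omega_k$ and its neighbours, and let $\chi_k$ be a smooth radial dyadic partition of unity subordinate to the $\Omega_k$. Put
\[
g_k=2^{-k\mu/2},\qquad T_k=2^k/g_k,\qquad h_k=2^kg_k,\qquad w_R(x)=R^{-1}\jb{x/R}^{-1-\delta}.
\]
Suppose $(i\partial_t+\Delta-V)v=G$ on $\R\times\Omega_k^*$, where $v$ has energies $|E|\ls\lambda^2$. Pairing with $v$ times a squared cutoff, and using Hardy's inequality at the $x_n$, gives
\begin{equation}\label{ell}
\|\nabla v\|_{\Omega_k}\ls(\lambda+g_k)\|v\|_{\Omega_k^*}+g_k^{-1}\|G\|_{\Omega_k^*}.
\end{equation}
The same is true with $V_1$ in place of $V$.

Let $H_k=-\Delta+\tilde\chi_kV_1$, where $\tilde\chi_k$ is a dyadic cutoff equal to $1$ on $\Omega_k$. Fujiwara \cite{Fu} proved that if a real potential has bounded derivatives of all orders $\ge2$, then its propagator has kernel $O(|t|^{-d/2})$ for $0<|t|\le\tau_0$, with constants depending only on those bounds. This applies uniformly to $T_k(\tilde\chi_kV_1)(T_k^{1/2}x)$, because $T_k^{1/2}\le2^k$. Therefore
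\begin{equation}\label{Fu}
\|e^{-itH_k}\|_{L^1\to L^\infty}\ls|t|^{-d/2},\qquad0<|t|\le\tau_0T_k.
\end{equation}

\begin{lemma}\label{glue}
Suppose that $S_kf$ is supported in $\R\times\Omega_k$ and
\[
\sum_k\big(T_k^{-1}\|S_kf\|^2+T_k\|(i\partial_t-H_k)S_kf\|^2\big)\le M^2\|f\|^2.
\]
Then $\sum_kS_k=UB$ with $U$ dispersive and $\|B\|\ls M$. The same holds for a single term with $-\Delta,\R^d,1$ in place of $H_k,\Omega_k,T_k$.
\end{lemma}

\begin{proof}
Take a smooth partition of unity $\eta_{k,n}(t)$ adapted to intervals $I_{k,n}$ of length $\tau_0T_k/2$. Let $\tilde\eta_{k,n}$ be continuous cutoffs equal to $1$ on $I_{k,n}$ and supported in its double. Define $(Bf)_{k,n}=T_k^{1/2}(i\partial_t-H_k)(\eta_{k,n}S_kf)$ and
\[
U(t)G=-i\sum_{k,n}T_k^{-1/2}\tilde\eta_{k,n}(t)1_{\Omega_k}\int_{I_{k,n}\cap\{s<t\}}e^{-i(t-s)H_k}G_{k,n}(s)\,ds.
\]
Then $\|B\|\ls M$, and $UB=\sum S_k$ by Duhamel's formula. The operator $U(t)U(t')^*$ is a sum of bounded multiples of $1_{\Omega_k}e^{-i(t-t')H_k}1_{\Omega_k}$ with $|t-t'|\le\tau_0T_k$. Only boundedly many terms are nonzero at each $(t,x)$. Hence $U$ is dispersive by \eqref{Fu}.
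\end{proof}

\subsubsection*{Modifiers on half spaces}
Write $x=(x_1,x')$; from here on $x_1$ denotes this coordinate. Let $\mathcal B$ be a closed ball on which $\xi_1\ge c_0>0$. Let $\rho\ge1$, and let $Q$ be real with
\begin{equation}\label{Q}
|\partial^\gamma Q(y)|\le\epsilon C_\gamma\jb y^{-\mu-|\gamma|}.
\end{equation}

\begin{lemma}\label{eik}
For small $\epsilon$ there are smooth functions $\Sigma_\pm$ on $\{\pm x_1>-2\rho\}\times\mathcal B$ with
\[
|\nabla_x\Sigma_\pm|^2+Q(x/\rho)=|\xi|^2,\qquad
|\partial_x^\gamma\partial_\xi^{\gamma'}(\nabla_x\Sigma_\pm-\xi)|\ls\epsilon\rho^{-|\gamma|}\jb{x_1/\rho}^{-\mu-|\gamma|}.
\]
\end{lemma}

\begin{proof}
By scaling and reflection we may take $\rho=1$ and the sign $+$. Put $l=3+x_1$ and solve
\[
X(t)=x+2t\xi+Y(t),\qquad Y(t)=2\int_0^\infty\min(t,s)\nabla Q(X(s))\,ds.
\]
If $|Y(t)|\le c_0t$, then $\jb{X(s)}\gtrsim l+s$, so $\int_0^\infty(|\nabla Q(X)|+s|\nabla^2Q(X)|)\,ds\ls\epsilon$. The equation is therefore a contraction for the norm $\sup_t|Y(t)|/t$. Differentiating it gives, by induction, $|\partial_x^\gamma\partial_\xi^{\gamma'}X(s)|\ls(l+s)l^{-|\gamma|}$ for all derivatives of positive order. Hence
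\[
\Xi=\dot X(0)/2=\xi+\int_0^\infty\nabla Q(X(s))\,ds
\]
obeys the bounds claimed for $\nabla_x\Sigma_+$. Conservation of energy gives $|\Xi|^2+Q(x)=|\xi|^2$.

The linearized equation is also a contraction in $L^\infty$, so $\partial_xX$ is bounded and $\partial_x\dot X(t)\to0$. Thus the conserved quantity $\partial_i\dot X\cdot\partial_jX-\partial_j\dot X\cdot\partial_iX$ vanishes. At $t=0$ this says that $\Xi$ is a gradient in $x$.
\end{proof}

Fix a sign. An \emph{amplitude} is a function $a(x,\xi)$ that vanishes for $\pm x_1<-\rho$, is supported in $\xi$ in a fixed compact subset of the interior of $\mathcal B$, and has bounded $\xi$-derivatives of all orders. Put
\begin{gather*}
J_af(x)=(2\pi)^{-d}\iint e^{i\Sigma_\pm(x,\xi)-iy\cdot\xi}a(x,\xi)f(y)\,dy\,d\xi,\\
\Phi(t,z)=\jb t^{-d/2}\min\{\jb z/\jb t,\jb t/\jb z\}.
\end{gather*}

\begin{lemma}\label{ker}
Let $K_{a,b}(t,x,y)$ be the kernel of $J_ae^{it\Delta}J_b^*$. For small $\epsilon$, all $M$, and uniformly in $\rho$:
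\begin{enumerate}
\item[(1)] $|K_{a,b}|\ls\Phi(t,x-y)$. If $t(x_1-y_1)\le0$, then $|K_{a,b}|\ls(1+|t|+|x-y|)^{-M}$.
\item[(2)] $J_a$ is bounded on $L^2$, and $f\mapsto(J_ae^{it\Delta}f)|_{x_1=s}$ is bounded from $L^2$ to $L^2_{t,x'}$, uniformly in $s$.
\item[(3)] If $a=\psi(x)\theta(\xi)$ is real, then $J_aJ_a^*-\psi\,\theta(D)^2\psi$ has kernel $O(\epsilon\jb{x-y}^{-M})$.
\end{enumerate}
\end{lemma}

\begin{proof}
A half space is convex, so the phase of $K_{a,b}$ is $(x-y)\cdot(\xi+e)-t|\xi|^2$, where $e(x,y,\xi)$ and all its $\xi$-derivatives are $O(\epsilon)$. Its gradient has size $\gtrsim|t|+|x-y|$ unless $|x-y|\le C|t|$ and $t(x_1-y_1)>c_0t^2$. In the first case we integrate by parts. In the second, $|x-y|\approx|t|$ and the Hessian is $-2t(I+O(\epsilon))$, so stationary phase gives $\jb t^{-d/2}$. This proves (1).

Part (2) follows from $TT^*$, Schur's test, and (1) with $t=0$ or $x_1=y_1$. For (3), replace $e$ by $\sigma e$, differentiate in $\sigma\in[0,1]$, and integrate by parts in $\xi$.
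\end{proof}

\subsubsection*{An estimate on the sphere}
Let $L=(-\Delta_{S^{d-1}}+(d-2)^2/4)^{1/2}$. We also write $L$ for its eigenvalues $\ell+(d-2)/2$. Let $\mathcal Z_\ell(\cos\theta)$ be the kernel of the $\ell$-th eigenprojection. The next lemma is a variant of the semiclassical dispersive estimate of \cite{BGT}.

\begin{lemma}\label{sph}
Let $h\ge1$. Let $\Psi$ and $b$ have bounded derivatives of all orders on $[0,y_0]$, with $\Psi'\approx1$ and $b=0$ near and beyond $y_0$. If $y_0$ is small in terms of the bounds for $\Psi'$ and $\Psi''$, then
\[
\Big|\sum_\ell\mathcal Z_\ell(\cos\theta)e^{-ih\Psi(L^2/h^2)}b(L^2/h^2)\Big|\ls h^{(d-1)/2}\qquad(0\le\theta\le\pi).
\]
\end{lemma}

\begin{proof}
For $L\gtrsim1$ we have the classical representation
\[
\mathcal Z_\ell(\cos\theta)=\sum_\pm e^{\pm iL\theta}z_\pm(L,\theta),\qquad
|\partial_L^jz_\pm|\ls L^{d-2-j}(1+L\sin\theta)^{-(d-2)/2}.
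\]
Indeed, for $d\ge3$ and $\theta\le\pi/2$, the Dirichlet--Mehler formula writes $\mathcal Z_\ell$ as a polynomial of degree $d-2$ in $L$ times $\int_{-1}^1e^{iL\theta s}(1-s^2)^{(d-4)/2}\vartheta(\theta,s)\,ds$, with $\vartheta$ smooth. Parity covers $\theta\ge\pi/2$, and $d=2$ is trivial.

The terms with $L\ls h^{1/2}$ contribute $O(h^{(d-1)/2})$. Split the rest smoothly into dyadic ranges $L\approx\Lambda\ls h$ and apply Poisson summation. The phases are $-G(L)\pm L\theta+2\pi nL$, where $G=h\Psi(L^2/h^2)$ satisfies
\[
G'\approx L/h,\qquad|G'|\le1,\qquad G''\approx1/h,\qquad|G^{(j)}|\ls h^{1-j}\quad(j\ge2).
\]
Their derivatives have size $\gtrsim\Lambda/h+|n|$, unless $n=0$, $\theta\le\pi/2$ and $\theta\approx\Lambda/h$. Integration by parts bounds the nonexceptional terms by $\Lambda^{d-1}(\Lambda^2/h)^{-M}$, and these bounds sum to $O(h^{(d-1)/2})$. There are $O(1)$ exceptional terms. Van der Corput's lemma bounds each by $h^{1/2}\Lambda^{d-2}(\Lambda\theta)^{-(d-2)/2}\approx h^{(d-1)/2}$.
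\end{proof}

\section{Proofs of main theorems}

Call a strongly continuous, bounded family $U$ \emph{normalized} if the kernel of $U(t)U(s)^*$ is $O(\Phi(t-s,x-y))$. This property survives averaging and multiplication by bounded functions of $x$. Since $\Phi(t,z+z')\ls\jb{z'}\Phi(t,z)$, it also survives composition on the left with an operator whose kernel is $O(\jb{x-y}^{-d-2})$. A finite sum $\sum U_iB_i$ with normalized $U_i$ is again of the form $UB$, on the direct sum of the Hilbert spaces.

\begin{proposition}\label{fast}
Fix a compact interval $I\subset(0,\infty)$ and the constants $C_\gamma$ in \eqref{Q}. Let $\epsilon$ and $\rho^{-1}$ be small, and put $\tilde V=Q(\cdot/\rho)$. Suppose that each $v=Sf$ has energies in $I$, and that $F=(i\partial_t+\Delta-\tilde V)v$ satisfies
\[
\|v\|_{L^\infty_tL^2_x}+\|w_\rho^{1/2}v\|+\|w_\rho^{-1/2}F\|\le\|f\|.
\]
Then $S=S'+UB$, where $N(S')\ls\rho^{-1/2}$, $\|B\|\ls1$, and $U$ is normalized with spatial frequencies in a fixed compact subset of $\R^d\setminus\{0\}$. All constants are uniform in $\rho$ and $Q$.
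\end{proposition}

\begin{proof}
Choose finitely many $\theta_m\in C_0^\infty$, $m\ge1$, with sum $1$ near $\{|\xi|^2\in I\}$, each supported in a ball whose closed triple avoids the origin. Put $\theta_0=1-\sum\theta_m$ and $v_m=\theta_m(D)v$. Then
\[
(i\partial_t+\Delta-\tilde V)v_m=F_m:=\theta_m(D)F+[\theta_m(D),\tilde V]v.
\]
Since $|\nabla\tilde V|\ls w_\rho$, Schur's test gives $\|w_\rho^{-1/2}F_m\|\ls\|f\|$.

(Step 1) Let $\mathcal R$ be a space-time multiplier equal to $(E-|\xi|^2)^{-1}$ on $I\times\operatorname{supp}\theta_0$ and smoothly cut off outside this set. It is bounded on $L^2_{t,x}$, on $L^\infty_tL^2_x$, and from the first space to the second. We have $v_0=\mathcal R(\tilde Vv_0+F_0)$, so $v_0=(1-\mathcal R\tilde V)^{-1}\mathcal RF_0$ for small $\epsilon$. Therefore
\[
\|v_0\|+\|(i\partial_t+\Delta)v_0\|\ls\|F_0\|\ls\rho^{-1/2}\|f\|.
\]
By Lemma \ref{glue} and Theorem \ref{HT}, we may take $S'f=v_0$.

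(Step 2) Fix $m\ge1$, and rotate so that $\xi_1\ge c_0$ on the triple $\mathcal B$ of the corresponding ball. Put $\omega(x_1)=\rho^{-1}\jb{x_1/\rho}^{-1-\delta}\ge w_\rho$ and $A(x_1)=\int_{-\infty}^{x_1}\omega$. Then $A$ is bounded and
\[
\frac d{dt}\int A|v_m|^2=2\re\int\omega\bar v_mD_1v_m+2\im\int A\bar v_mF_m.
\]
Here $D_1v_m=\sigma(D)v_m$ for a smooth symbol $\sigma\ge c_0$ that is constant near infinity. Also $\|[\omega^{1/2},\sigma(D)]\omega^{-1/2}\|\ls\rho^{-1}$. For large $\rho$ the first term on the right is thus at least $c_0\int\omega|v_m|^2$. Integrating in time gives
\begin{equation}\label{dir}
\|\omega^{1/2}v_m\|+\|\omega^{-1/2}F_m\|\ls\|f\|.
\end{equation}

(Step 3) Take a smooth real $\psi$ with $\psi(s)=0$ for $s\le-1$ and $\psi(s)^2+\psi(-s)^2=1$. Take a real $\theta$, compactly supported inside $\mathcal B$, with $\theta\theta_m=\theta_m$. Let $J_\pm$ have phase $\Sigma_\pm$ and amplitude $a=\psi(\pm x_1/\rho)\theta(\xi)$. By Lemma \ref{ker}(3),
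\[
\sum_\pm J_\pm J_\pm^*=\theta(D)^2-K,\qquad|K(x,y)|\ls(\epsilon+\rho^{-1})\jb{x-y}^{-d-2}.
\]
Kernels with this decay form a Banach algebra, so a Neumann series gives
\[
v_m=\theta(D)(1-K)^{-1}\sum_\pm J_\pm J_\pm^*v_m.
\]
It remains to factor $f\mapsto JJ^*v_m$, for $J=J_\pm$, through a normalized family.

(Step 4) By Lemma \ref{eik}, $(-\Delta+\tilde V)J+J\Delta=\omega J_b$, where
\[
b=-\omega^{-1}(2i\nabla\Sigma_\pm\cdot\nabla a+ia\Delta\Sigma_\pm+\Delta a)
\]
is an amplitude. Hence $(i\partial_t+\Delta)J^*v_m=J_a^*F_m+J_b^*\omega v_m$. By \eqref{dir}, $JJ^*v_m$ is the sum of $Je^{it\Delta}J^*v_m(0)$ and two terms
\[
\int_0^tJe^{i(t-s)\Delta}J_c^*\,\omega^{1/2}G(s)\,ds,\qquad c\in\{a,b\},
\]
where $G$ is linear in $f$ and $\|G\|\ls\|f\|$. The family $Je^{it\Delta}$ is normalized by Lemma \ref{ker}.

Let $\Gamma_{y_1}:L^2_{s,y'}\to L^2$ be the adjoint of the restriction of $J_ce^{is\Delta}$ to the hyperplane at $y_1$. It is uniformly bounded by Lemma \ref{ker}(2). Write $\int_0^t=\int_{-\infty}^t-\int_{-\infty}^0$. The second integral is $Je^{it\Delta}$ applied to $\int\omega^{1/2}\Gamma_{y_1}(1_{s<0}G)\,dy_1$, whose norm is $O(\|G\|)$. The first equals
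\[
\int\omega(y_1)^{1/2}1_{x_1>y_1}Je^{it\Delta}\,\Gamma_{y_1}G(y_1)\,dy_1+\mathcal E(t)\omega^{1/2}G,
\]
where $\mathcal E$ has kernel $(1_{t>s}-1_{x_1>y_1})K_{a,c}(t-s,x,y)$. The integral factors through an average of normalized families. By Lemma \ref{ker}(1), the kernel of $\mathcal E$ decays rapidly in $(t-s,x-y)$. So $\mathcal E(t):L^2_{s,y}\to L^2_x$ is itself normalized.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} (1)]
Take a smooth $m$ with $0\le m\le1$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For a large constant $\Lambda$ and $j\in\mathbb Z$, put
\[
\lambda_j=\Lambda2^{-j\mu/2},\qquad m_j(E)=m(E/\lambda_j^2),\qquad\chi_{>j}=\sum_{k\ge0,\,k>j}\chi_k.
\]
Then
\begin{equation}\label{split}
e^{-itH}P=\sum_{j\in\mathbb Z}\chi_{>j}e^{-itH}(m_j-m_{j+1})(H)P+\sum_{k\ge0}\chi_ke^{-itH}m_k(H)P.
\end{equation}
Both sums are finite on the dense set of data with compact spectral support in $(0,\infty)$.

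(Step 1) We treat the first sum, using only $\beta\ge1$. Let $u=e^{-itH}(m_j-m_{j+1})(H)Pf$ and $R=2^{\max(j,0)}$. For $j<0$ let $\tilde V=V_1$. For $j\ge0$ let $\tilde V=(1-\chi_0(4x/R))V_1$. Then
\[
F:=(i\partial_t+\Delta-\tilde V)\chi_{>j}u=[\Delta,\chi_{>j}]u+\chi_{>j}V_2u,
\]
and we claim that
\begin{equation}\label{hyp}
\lambda_j\|w_R^{1/2}u\|^2+\lambda_j^{-1}\|w_R^{-1/2}F\|^2\ls\|u(0)\|^2.
\end{equation}
The first term is bounded by summing \eqref{K} over dyadic radii $\ge R$. For $j\ge0$, the commutator is $O(R^{-1}|\nabla u|+R^{-2}|u|)$ and is supported in $|x|\approx R$, so \eqref{ell} applies. On $|x|\ge1$ we have $|\chi_{>j}V_2|\ls\lambda_jw_R$. The region $|x|\le1$ occurs only for $j<0$, where Hardy's inequality and \eqref{ell} give $\|V_2u\|^2_{\{|x|\le1\}}\ls\lambda_j\|u(0)\|^2$. This proves \eqref{hyp}.

Rescale by $(t,x)\mapsto(t/\lambda_j^2,x/\lambda_j)$. Then \eqref{hyp} becomes, up to a constant, the hypothesis of Proposition \ref{fast} with
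\[
I=[2^{-\mu},2],\qquad\rho=\rho_j=\lambda_jR\ge\Lambda,\qquad Q=\lambda_j^{-2}\tilde V(R\,\cdot),\qquad\epsilon=\Lambda^{-2}.
\]
The constants in \eqref{Q} do not depend on $j$ or $\Lambda$, and we now fix $\Lambda$ large. Undoing the scaling, the $j$-th term of \eqref{split} is $S_j'+U_jB_j$. We have $\sum N(S_j')\ls\sum\rho_j^{-1/2}<\infty$, and $\sum\|B_jf\|^2\ls\|f\|^2$ by the spectral theorem.

The family $U(G_j)_j=\sum_jU_jG_j$ is dispersive. It is bounded because the frequency supports of the $U_j$ have bounded overlap. Its kernel is controlled by
\[
\sum_j\lambda_j^d\Phi(\lambda_j^2t,\lambda_jz)\ls|t|^{-d/2}.
\]
To see this, note that the terms with $\lambda_j^2|t|\le1$ are dominated by a geometric series. The others are $\ls|t|^{-d/2}\min(s_j,1/s_j)$, where $s_j=\jb{\lambda_jz}/(\lambda_j^2|t|)$ increases at least geometrically in $j$. Theorem \ref{HT} now bounds the first sum in \eqref{split}.

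(Step 2) Let $u_k=e^{-itH}m_k(H)Pf$, and let $f_\lambda=1_{[\lambda^2,4\lambda^2)}(H)Pf$ for dyadic $\lambda$. Plancherel's theorem in time, \eqref{K} and \eqref{ell} give
\begin{equation}\label{slow}
\|u_k\|^2_{\Omega_k^*}+g_k^{-2}\|\nabla u_k\|^2_{\Omega_k}\ls T_k\sum_{\lambda\ls g_k}(\lambda/g_k)^{\beta-1}\|f_\lambda\|^2.
\end{equation}
We have $(i\partial_t-H_k)\chi_ku_k=[\Delta,\chi_k]u_k+\chi_kV_2u_k$. Its norm is $\ls T_k^{-1}(\|u_k\|_{\Omega_k^*}+g_k^{-1}\|\nabla u_k\|_{\Omega_k})$, by Hardy's inequality if $k=0$. For $\beta>1$, the right side of \eqref{slow} divided by $T_k$ has sum $O(\|f\|^2)$ over $k$. Lemma \ref{glue} and Theorem \ref{HT} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1} (2)]
We may assume $V_1=-Zr^{-\mu}$ for $r=|x|\ge1$. Step 1 above is unchanged, and Step 2 bounds each single term $\chi_ku_k$. It remains to treat $\sum_{k\ge4}\chi_ku_k$.

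Let $u=e^{-itH}Pf$ and $\psi(E,r)=r^{(d-1)/2}\hat u(E,r\,\cdot)\in L^2(S^{d-1})$. We write $|\cdot|$ for the norm of this space and $'$ for $\partial_r$. For $r\ge1$,
\[
\psi''+\kappa^2\psi=F,\qquad\kappa^2=g^2-L^2/r^2,\qquad g^2=E+Zr^{-\mu},
\]
where $F=(V_2-\frac1{4r^2})\psi$ satisfies $|F|\ls r^{-1-\delta}g|\psi|$. By \eqref{K} with $\beta=1$ and \eqref{ell},
\begin{equation}\label{e}
\int_R^{2R}e(r)\,dr\ls R\|f\|^2\quad(R\ge1),\qquad e(r):=\int_0^\infty\Big(g|\psi|^2+\frac{|\psi'|^2}g+\frac{|L\psi|^2}{r^2g}\Big)dE.
\end{equation}
In particular $\int_1^\infty r^{-1-\delta}e(r)\,dr\ls\|f\|^2$.

(Step 1: large angular momentum.) Put $b=1/g$ and
\[
\mathcal F=b(|\psi'|^2+\jb{\kappa^2\psi,\psi})-b'\re\jb{\psi,\psi'}.
\]
Then $\int|\mathcal F|\,dE\ls e(r)$, and direct differentiation gives
\[
\mathcal F'=\frac{2g(rg)'}{(rg)^3}|L\psi|^2+\re\jb{F,2b\psi'-b'\psi}-b''\re\jb{\psi,\psi'}.
\]
We have $(rg)'\ge(1-\mu/2)g$. The last two terms are $O(r^{-1-\delta}e(r))$ after integration in $E$. Integrating between radii at which $e(r)\ls\|f\|^2$, we obtain the Morawetz type bound
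\begin{equation}\label{rad}
\int_2^\infty\!\!\int_0^\infty r^{-3}g^{-1}|L\psi|^2\,dE\,dr\ls\|f\|^2.
\end{equation}

Let $h(r)=r^{1-\mu/2}$ and $\eta=m(L^2/(ch(r))^2)$, where $c>0$ is small and $16c^2\le Z$. Let $\Pi_k$ be the projection onto $L\ge ch_k/2$. On $\Omega_k^*$ and for the energies of $u_k$ we have $g\approx g_k$. Hence \eqref{rad} gives $\sum_kT_k^{-1}\|\Pi_ku_k\|^2_{\Omega_k^*}\ls\|f\|^2$.

Next, $(i\partial_t+\Delta-V_1)\Pi_ku_k=\Pi_kV_2u_k$ on $\Omega_k^*$, and $\|V_2u_k\|_{\Omega_k^*}\ls2^{-k\delta}T_k^{-1/2}\|f\|$ by \eqref{slow}. So \eqref{ell} gives $\sum_kT_k^{-1}g_k^{-2}\|\nabla\Pi_ku_k\|^2_{\Omega_k}\ls\|f\|^2$. Finally,
\[
(i\partial_t-H_k)\chi_k(1-\eta)u_k=[\Delta,\chi_k(1-\eta)]\Pi_ku_k+\chi_k(1-\eta)V_2u_k,
\]
and the commutator involves only radial derivatives. Therefore Lemma \ref{glue} applies to $\sum_{k\ge4}\chi_k(1-\eta)u_k$.

(Step 2: reduction to WKB waves.) For each eigenvalue $L$, let $r_L$ be the least $r\ge1$ with $L\le2ch(r)$. If $r\ge r_L$ and $E\ge-\frac12Zr^{-\mu}$, then $\kappa^2\approx|E|+s^{-\mu}$ at all radii $s\in[r_L,r]$. The functions
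\[
\varphi_\pm=\kappa^{-1/2}\exp\Big(\pm i\int_{r_L}^r\kappa\,ds\Big)
\]
have Wronskian $2i$, and $\varphi_\pm''+\kappa^2\varphi_\pm=\tau\varphi_\pm$ with $\tau=\kappa^{1/2}(\kappa^{-1/2})''=O(r^{-2})$. For $E>0$ and $r\ge r_L$, variation of constants gives
\[
\psi=\sum_\pm\varphi_\pm c_\pm,\qquad c_\pm=\pm\frac{\varphi_\mp\psi'-\varphi_\mp'\psi}{2i},\qquad c_\pm'=\pm\frac{\varphi_\mp(F-\tau\psi)}{2i}.
\]
Set $c_\pm$ and $c_\pm'$ equal to zero for other $(E,r,L)$. In $\mathcal K=L^2(\R_E;L^2(S^{d-1}))$ we have $\|c_\pm(r)\|^2\ls e(r)$ and $\|c_\pm'(r)\|^2\ls r^{-2-2\delta}e(r)$. So the limits $c_\pm(\infty)$ exist in each eigenspace of $L$, and by \eqref{e} and Fatou's lemma
\begin{equation}\label{c}
\|c_\pm(\infty)\|^2+\int_1^\infty s^{1+\delta}\|c_\pm'(s)\|^2\,ds\ls\|f\|^2.
\end{equation}

Choose $\tilde m\in C_0^\infty((-Z/16,\infty))$ equal to $m(\cdot/\Lambda^2)$ on $[0,\infty)$. This extension to negative energies removes the jump at $E=0$. For $G\in\mathcal K$ define
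\[
\W_k^\pm G=(2\pi)^{-1/2}r^{-(d-1)/2}\chi_k\,\eta\int e^{-itE}\tilde m(E/g_k^2)\varphi_\pm G(E)\,dE,\qquad\W^\pm=\sum_{k\ge4}\W_k^\pm.
\]
Then
\[
\sum_{k\ge4}\chi_k\eta u_k=\sum_\pm\Big(\W^\pm c_\pm(\infty)-\int_1^\infty1_{|x|<s}\W^\pm c_\pm'(s)\,ds\Big).
\]
By \eqref{c} and averaging with the weight $s^{-1-\delta}$, it suffices to prove $N(\W^\pm)<\infty$. The two signs are alike, so we take $+$ and omit it.

Plancherel's theorem and the equation for $\varphi_+$ give
\begin{equation}\label{Wk}
\|\W_kG\|^2\ls T_k\|G\|^2,\qquad\|(i\partial_t-H_k)\W_kG\|^2\ls T_k^{-1}\|G\|^2.
\end{equation}
By Lemma \ref{glue}, $N(\W_k)\ls1$ and $\|\W_k(t)\|\ls1$, uniformly in $k$ and $t$.

(Step 3: the kernel between two annuli.) We claim that for $k-l\ge n_0$, with $n_0$ large, the kernel of $\W_k(t)\W_l(0)^*$ is bounded by
\begin{equation}\label{off}
C\,T_k^{-d/2}(g_l/g_k)^{(d-2)/2}\jb{t/T_k}^{-2}.
\end{equation}
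Let the two points have radii $r\approx2^k$ and $r_1\approx2^l$ and make an angle $\theta$. Substitute $E=g_k^2z$ and $L^2=h_l^2y$. The kernel becomes
\[
2^{-(k+l)(d-1)/2}g_k^2(g_kg_l)^{-1/2}\sum_\ell\mathcal Z_\ell(\cos\theta)\int e^{ih_k(\Psi_0(z)-zt/T_k)-ih_l\Psi_1(z,y)}b(z,y)\,dz.
\]
Here $b$ is bounded in $C^\infty$ and supported where $z\in\operatorname{supp}\tilde m$ and $y\le y_0/2$, with $y_0=4c^2h(r_1)^2/h_l^2\approx c^2$. The phases are
\[
\Psi_0=h_k^{-1}\int_{r_1}^rg\,ds,\qquad\Psi_1=h_l^{-1}\int_{r_1}^r(g-\kappa)\,ds.
\]
For $y\le y_0$ and $z$ in a compact subinterval of $(-Z/8,\infty)$, we have $g\approx\kappa\approx s^{-\mu/2}$ on $[r_1,r]$. It follows that $\Psi_0$ and $\Psi_1$ are bounded in $C^\infty$, uniformly in small $c$, and that
\[
\Psi_0''=-\frac{g_k^4}{4h_k}\int_{r_1}^r\frac{ds}{g^3}\approx-1,\qquad\partial_y\Psi_1=\frac{h_l}2\int_{r_1}^r\frac{ds}{s^2\kappa}\approx1.
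\]
Also $h_l/h_k$ is small when $n_0$ is large.

Fix a compact interval $I'\subset(-Z/8,\infty)$ containing $\operatorname{supp}\tilde m$ in its interior. Suppose first that $t/T_k\notin\Psi_0'(I')$. Then the $z$-derivative of the phase has size $\gtrsim h_k\jb{t/T_k}$ on the support of $b$. Integration by parts bounds the sum by $h_l^{d-1}(h_k\jb{t/T_k})^{-M}$.

Otherwise $|t|\ls T_k$, and for each $y$ there is a unique nondegenerate critical point $z(y)$ near $I'$, with bounded derivatives in $y$. By stationary phase with parameters, the integral equals $h_k^{-1/2}e^{-ih_l\Psi(y)}b_1(y)$ up to a constant phase. Here $b_1$ and $\Psi$ are bounded in $C^\infty$, and $\Psi'(y)=(\partial_y\Psi_1)(z(y),y)\approx1$. If $c$ was chosen small, Lemma \ref{sph} applies.

In both cases the sum is $O(h_k^{-1/2}h_l^{(d-1)/2}\jb{t/T_k}^{-2})$. Multiplying by the prefactor gives \eqref{off}.

(Step 4: summation.) Let $n=k-l\ge n_0$, and put
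\[
A_n=(g_l/g_k)^{(d-2)/2}=2^{n\mu(d-2)/4},\qquad B_n=(T_l/T_k)^{1/2}=2^{-n(2+\mu)/4}.
\]
The operator $W_1\W_k\W_l^*W_2$ obeys the following bounds when $W_1,W_2$ have norm one in the space shown:
\[
\begin{array}{c|cccc}
\text{space}&L^4_tL^2_x&L^\infty_tL^2_x&L^\infty_tL^\infty_x&L^2_tL^\infty_x\\
\text{class}&\Sc^2&\Sc^\infty&\Sc^\infty&\Sc^\infty\\
\text{bound}&A_nT_k^{(1-d)/2}&A_nT_k^{1-d/2}&B_nT_k&1
\end{array}
\]
The first two follow from \eqref{off} and Young's inequality, the third from \eqref{Wk}, and the last from $\|\W_k(t)\|\ls1$.

For $q\ge q_*$, interpolate the first three with weights $2/p'$, $1/q'-2/p'$ and $1/q$. The powers of $T_k$ cancel. We obtain a bound in $\Sc^{p'}$, for $W_i\in L^{2p'}_tL^{2q'}_x$, by
\[
A_n^{1/q'}B_n^{1/q}\le2^{-n(2-\mu)/(4q)},
\]
because $(d-2)(q-1)\le2$. For $1<q<q_*$, interpolate the case $q=q_*$ with the last bound. The case $q=1$ of the theorem is trivial.

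Taking adjoints, and using $N(\W_k)\ls1$ when $|k-l|<n_0$, we conclude that for some $\epsilon>0$
\[
\|W\W_k\W_l^*W\|_{\Sc^{\alpha'}}\ls2^{-\epsilon|k-l|}a_ka_l,\qquad a_k=\|1_{\Omega_k}W\|_{L^{2p'}_tL^{2q'}_x},
\]
with the weak class if $q=q_*$. Since $\alpha'\ge\max\{p',q'\}$, Minkowski's inequality gives $\|a\|_{\ell^{2\alpha'}}\ls\|W\|_{L^{2p'}_tL^{2q'}_x}$. For fixed $k-l$, sum over $k$ in each residue class modulo $3$ by \eqref{block}. Then sum over $k-l$. This proves $N(\W)<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We verify \eqref{K}. For positive potentials, low energy estimates of this kind go back to Nakamura \cite{N}; we give a direct proof that allows singularities and potential wells.

Let $u=e^{-itH}f$ with $f=1_{[\lambda^2,4\lambda^2]}(H)f$. Put $\I(\omega)=\iint\omega|u|^2$ and $\J(\omega)=\iint\omega|\nabla u|^2$. These are finite for $\omega\ls w_1$, by the limiting absorption principle and \eqref{ell}. By Plancherel's theorem, $\J(\omega)+\I(\omega V-\frac12\Delta\omega)$ lies between $\lambda^2\I(\omega)$ and $4\lambda^2\I(\omega)$. If $\omega$ is a sum of weights $w_R$ with $R\ge1$, Hardy's inequality therefore gives
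\begin{equation}\label{E}
\J(\omega)\ls\I\big((\lambda^2+\jb x^{-\mu})\omega\big),\qquad\lambda^2\I(\omega)\ls\J(\omega)+\I(\jb x^{-\mu}\omega).
\end{equation}
We also use the Morawetz identity
\begin{multline}\label{Mor}
\frac d{dt}\,2\im\int\bar u\nabla a\cdot\nabla u=\int4\nabla^2a(\nabla u,\nabla\bar u)-(\Delta^2a+2\nabla a\cdot\nabla V_1)|u|^2\\
+2V_2\big(\Delta a|u|^2+2\re\bar u\nabla a\cdot\nabla u\big)\,dx.
\end{multline}
Let $a_R$ be the radial function with $a_R'(r)=\int_0^rw_R$. Then $\nabla^2a_R\ge w_R$ and $|\nabla a_R|\ls1$ for all $R>0$. For $R\ge1$ we also have $|\Delta a_R|\ls\jb x^{-1}$ and $|\Delta^2a_R|\ls\jb x^{-3}$.

(Step 1: $\lambda\ge\lambda_0>0$.) Let $w=w_1+w_R$. Take for $a$ the sum of $a_1$, $a_R$, and the translates of $a_\eta$ centred at the singular points, where $\eta>0$ is small. Let $\mathcal O$ be the union of the balls of radius $2\eta$ about these points. By Hardy's inequality, the terms in \eqref{Mor} other than the Hessian are bounded, after integration in time, by
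\[
C\J(1_{\mathcal O})+C_\eta\big(\I(w_1)+\I(w_1)^{1/2}\J(w_1)^{1/2}\big),
\]
with $C$ independent of $\eta$. As $\nabla^2a\gtrsim\eta^{-1}$ on $\mathcal O$, the first term is absorbed for small fixed $\eta$. The boundary terms are $O(\lambda\|f\|^2)$. Using \eqref{E} we get
\[
\J(w)+\lambda^2\I(w)\ls\lambda\|f\|^2+\I(w_1).
\]
For large $\lambda$ the last term is absorbed. For bounded $\lambda\ge\lambda_0$ it is $O(\|f\|^2)$ by the limiting absorption principle. So \eqref{K} holds for $\lambda\ge\lambda_0$ with any $\beta$, and Theorem \ref{T1}(1) gives the first assertion.

(Step 2: small $\lambda$ under (R).) Integrating (R) along rays shows that $V\gtrsim|x|^{-\mu}$ for large $|x|$. Thus the negative part $V_-$ has compact support, and $\int V_-|u(t)|^2\to0$ as $|t|\to\infty$. Hence $\limsup_{|t|\to\infty}\|\nabla u(t)\|\le2\lambda\|f\|$.

Let $R\ge R_\lambda:=\lambda^{-2/\mu}$ and $w=w_{R_\lambda}+w_R$, and put
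\[
X=\J(w)+\I(\jb x^{-1-\mu}),\qquad Y=\I(\jb x^{-1-\mu-\delta}).
\]
By \eqref{E}, $\lambda^2\I(w)\ls X$. Since $\lambda^2w_1\ls\jb x^{-1-\mu}+\lambda^2w$, we also get $\J(w_1)\ls X$. Apply \eqref{Mor} with the radial function given by $a'(r)=\zeta(r)(1+\int_0^rw)$, where $\zeta$ increases smoothly from $0$ at $r=1$ to $1$ at $r=2$. Using (R), and \eqref{ell} on bounded sets, we find $X\ls\lambda\|f\|^2+Y+Y^{1/2}\J(w_1)^{1/2}$. Therefore
\begin{equation}\label{XY}
X\ls\lambda\|f\|^2+Y.
\end{equation}

We claim that for any $\eta,R_0>0$ and all sufficiently small $E>0$, every solution $v\in H^2_{\rm loc}$ of $(H-E)v=0$ satisfies
\[
\|v\|_{L^2(|x|\le R_0)}\le\eta\|\jb x^{-(1+\mu)/2}v\|.
\]
If not, there are solutions $v_n$ with $E_n\downarrow0$ and weighted norm one, which converge weakly in the weighted space and strongly in $L^2_{\rm loc}$ to some $v\ne0$ with $Hv=0$. Agmon's inequality
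\[
\int e^{2\sigma}(V-|\nabla\sigma|^2)|v|^2\le0,\qquad\sigma=\min\{c'\jb x^{1-\mu/2},\,M-c'\jb x^{1-\mu/2}\},
\]
with $c'$ small and $M\to\infty$, shows that $v$ decays faster than any power in the $L^2$ sense. So does $\nabla v$. Green's formula then gives $E_n\jb{v_n,v}=0$. Letting $n\to\infty$ yields $v=0$, a contradiction.

Apply the claim to $\hat u(E)$. Since $Y$ has the extra decay $\jb x^{-\delta}$, we get $Y=o(X)$ uniformly as $\lambda\to0$. Then \eqref{XY} gives $X\ls\lambda\|f\|^2$. Consequently $\|u\|^2_{\{|x|\le R\}}$ is $\ls R^{1+\mu}\lambda\|f\|^2$ for all $R\ge1$, and $\ls R\lambda^{-1}\|f\|^2$ for $R\ge R_\lambda$. This is \eqref{K} with $\beta=2$, so Theorem \ref{T1}(1) applies.

(Step 3: small $\lambda$ under (A).) We use Skibsted's Besov space bound \cite[Theorem 1.3]{Sk}. Its hypotheses are that $V$ is the sum of a symbol $V^0$ of order $-\mu$ with
\[
V^0\le-c\jb x^{-\mu},\qquad-2V^0-x\cdot\nabla V^0\ge c|V^0|,
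\]
and a remainder that is $O(|x|^{-1-\mu/2-\delta})$ at infinity and locally in $L^s$ for some $s>\max\{2,d/2\}$. They hold with $V^0=-Z\jb x^{-\mu}$. The theorem gives, for bounded $E>0$, small $\epsilon>0$ and $R\ge1$,
\[
\|1_{|x|\le R}(H-E-i\epsilon)^{-1}1_{|x|\le R}\|\ls R\,(E+R^{-\mu})^{-1/2}.
\]
By Kato's theorem this implies \eqref{K} with $\beta=1$ for bounded $\lambda$. Together with Step 1, Theorem \ref{T1}(2) completes the proof.
\end{proof}

\end{document}
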